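\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Sbar}{\overline{S}}
\newcommand{\Pibar}{\overline{\Pi}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}

\title{Non-generic algebraic points are polynomially few}
\author{Claude}
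\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a smooth projective family over a curve, defined over a number field, whose monodromy Lie algebra is spanned by logarithms of local monodromies. We prove that at most $d^{c}$ points of degree at most $d$ have a fibre with an extra absolute Hodge tensor. The points may have any height, and the bound is optimal up to the value of $c$. For these families this gives a polynomial form of the finiteness theorem of Cadoret and Tamagawa. In a Lefschetz pencil of odd-dimensional hypersurfaces, it gives the Tate conjecture for all powers of all but $d^{c}$ of the fibres of degree at most $d$. We also show that a height bound of Andr\'e's type holds outside a set of heights of arbitrarily small logarithmic density, without assuming a maximal degeneration.

The proofs rest on an approximation theorem for covers of the line whose constants are polynomial in the degree and ramification of the cover.
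\end{abstract}

\tableofcontents

\section{Introduction}

Baldi, Binyamini and Urbanik \cite{BBU} showed that a family over a number field has a dense set of Hodge generic algebraic points. Here we ask how many algebraic points \emph{fail} to be generic, allowing both the degree and the height to be arbitrary. Our answer is Theorem \ref{thm:hodge}. It comes from a statement about $\ell$-adic local systems, Theorem \ref{thm:general}, and ultimately from a Diophantine statement about covers of the line, Theorem \ref{thm:covers}. We begin with hypersurfaces, where the consequences are easiest to state.

Throughout, $K\subset\Qbar\subset\C$ is a number field and $S$ is a smooth geometrically connected curve over $K$, with smooth compactification $\Sbar$. The points of $\Sbar\setminus S$ are called \emph{cusps}. For $x\in S(\Qbar)$ we put $\deg x=[K(x):K]$. We fix a Weil height $h\geq1$ on $\Sbar$ attached to an ample divisor over $K$.

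\subsection{Main motivic result}

\begin{thm}\label{thm:pencil}
Let $X\to S\subset\PP^1$ be the smooth part of a Lefschetz pencil over $K$ of hypersurfaces of odd dimension $n$, with $n$-th Betti number at least $4$. Let $\ell$ be a prime. There is a constant $c$ such that, for every $d\geq2$, all but at most $d^c$ of the points $x\in S(\Qbar)$ with $\deg x\leq d$ have the following properties.
\begin{enumerate}
\item[(1)] The image of Galois is open in $\operatorname{GSp}(H^n(X_{x,\Qbar},\Q_\ell))$.
\item[(2)] The $\ell$-adic Tate conjecture holds for every power of $X_x$.
\item[(3)] Every absolute Hodge class on a power of $X_x$ is algebraic.
\end{enumerate}
\end{thm}

For comparison, the arguments of \cite[\S6.3]{BBU} give these properties on a set of rational integers of density one. They also give results on Hodge classes and periods that we do not address.

\subsection{Algebraic points of the Hodge locus}

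Let $f:X\to S$ be smooth and projective over $K$, and let $\V=R^jf_*\Q$. Write $\mathbf M$ for the identity component of the Zariski closure of the monodromy group. We say that $\V$ \emph{degenerates} if $\Lie\mathbf M$ is spanned by the conjugates, under the monodromy group, of the logarithms of the unipotent parts of the local monodromies at the cusps. If $\mathbf M$ is $\Q$-simple, this just asks for one local monodromy of infinite order.

We call $x\in S(\Qbar)$ \emph{absolutely special} if $\V_x$ has an absolute Hodge tensor that is not fixed by $\mathbf M$. If the word ``absolute'' is dropped, the theorem of the fixed part shows that we obtain exactly the points that are not Hodge generic.

\begin{thm}\label{thm:hodge}
Suppose that $\V$ degenerates. There is a constant $c$ such that, for every $d\geq2$,
\[
\#\{x\in S(\Qbar):\ x\text{ is absolutely special and }\deg x\leq d\}\ \leq\ d^{\,c}.
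\]
\end{thm}

Algebraic classes are absolute Hodge, and so are all Hodge tensors of abelian varieties and K3 surfaces \cite{DMOS}. We therefore get the following.

\begin{cor}
Suppose that $\V$ degenerates, and let $d\geq2$.
\begin{enumerate}
\item[(1)] If the fibres are abelian varieties or K3 surfaces, the tensorial Hodge locus of $\V$ has at most $d^c$ points of degree at most $d$.
\item[(2)] If $j=2$, then for any kind of fibre, the Picard number exceeds its generic value at no more than $d^c$ points of degree at most $d$.
\end{enumerate}
\end{cor}

After adding a level structure, part (1) covers every curve in $Y(1)^n$ and every Hodge generic curve in $\mathcal A_g$ whose closure in $\mathcal A_g$ is not complete.

\begin{rem}
A power of $d$ cannot be avoided. In the Legendre family the special points are the CM points. The class number of discriminant $-\Delta$ is $O_\varepsilon(\Delta^{1/2+\varepsilon})$, so there are $\gg_\varepsilon d^{2-\varepsilon}$ CM points of degree at most $d$.
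\end{rem}

When the $G$-function method applies, it shows that special points satisfy $h(x)\ll(\deg x)^A$ for some $A$. Such a bound is a principal input of the Pila--Zannier strategy. It is usually derived from a strong hypothesis on the fibre at the centre of the expansion, such as maximal degeneration. Under our weaker hypothesis it still holds for almost all orders of magnitude of the height.

\begin{thm}\label{thm:heights}
Suppose that $\V$ degenerates. For every $\varepsilon>0$ there is an $A$ such that the set of integers
\[
\{\lfloor\log h(x)\rfloor:\ x\text{ is absolutely special and }h(x)>(\deg x)^A\}
\]
has upper density at most $\varepsilon$.
\end{thm}

These results stop short of what is conjectured in three ways. We cannot remove the exceptional heights from Theorem \ref{thm:heights}, so we do not obtain the finiteness predicted by the Zilber--Pink conjecture. When $\V$ does not degenerate, we can count only integral points. Finally, we need the Hodge tensors in question to be Tate tensors for at least one prime, which is why they are assumed to be absolute.

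\subsection{Strategy: approximating several cusps at once}

A special point $x$ has a small $\ell$-adic Galois image. It therefore lifts, with no extension of its field of definition, to covers $Y\to S$ of level $\ell^n$ and of large degree. The argument has three steps.

\begin{enumerate}
\item[(1)] \emph{Special points are nearly integral.} Suppose that $x$ reduces to a cusp at a good prime. Then its Galois image contains an open subgroup of a local monodromy group, and this confines its lift to a small proportion of the cusps of $Y$. By Runge's argument, a fixed finite set of places must then account for a definite fraction of $h(x)$. At one of these places the lift is very close to a cusp of $Y$.

\item[(2)] \emph{The cusps share their field of definition.} A cusp of $Y$ can have large degree, so one close point gives no contradiction. Now take $N$ special points, with covers $Y_1,\dots,Y_N$. The number of functions on $Y_1\times\dots\times Y_N$ grows exponentially with $N$, while the degree of a tuple of cusps is bounded independently of $N$. So there is an auxiliary function of small height that vanishes to very high order at the tuple of cusps. By the product formula it also vanishes at the tuple of lifts.

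\item[(3)] \emph{Two zero estimates.} Roth's lemma shows that the $N$ heights cannot be large and far apart. Vanishing on a grid shows that few points can have comparable heights.
\end{enumerate}

Step (2) is an \'etale version of the main idea of \cite[\S1.3]{BBU}, where several points are used to eliminate the period matrix at the base point. There the points lie on a fixed curve in $S^N$. Here they are independent, so we can treat arbitrary sets of points.

To keep everything polynomial in $d$, we let the degree of the auxiliary function tend to infinity while the covers stay fixed. The equations of the covers and the discriminants of the fields then drop out of the estimates. Only radii of convergence remain, and a theorem of Dwork and Robba bounds these from below.

\subsection{Plan of the paper}

Section \ref{sec:background} states the general $\ell$-adic theorem and reviews earlier work. Section \ref{sec:tools} collects the Diophantine tools, and Section \ref{sec:covers} proves the approximation theorem. Section \ref{sec:monodromy} constructs the covers and carries out step (1). The announced results are deduced in Section \ref{sec:applications}.

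\section{Exceptional points: background and general results}\label{sec:background}

\subsection{$\ell$-adic local systems}

By a \emph{local system} we mean a continuous representation $\rho:\pi_1(S)\to\GL_m(\Z_\ell)$ of the \'etale fundamental group that extends to a model of $S$ over $\mathcal O_K[1/M]$, for some integer $M\geq1$. The cohomology of a smooth projective family, modulo torsion, is an example. Put
\[
\Pi=\rho(\pi_1(S)),\qquad \Pibar=\rho(\pi_1(S_{\Qbar})),\qquad \fg=\Lie\Pibar .
\]
A point $x\in S(\Qbar)$ determines, up to conjugacy, the image $\Pi_x\subset\Pi$ of the absolute Galois group of $K(x)$. Put $\fk_x=\fg\cap\Lie\Pi_x$. The image of $\Pi_x$ in $\Pi/\Pibar$ is open, so
\[
\delta(x):=\dim\Pi-\dim\Pi_x=\dim\fg-\dim\fk_x .
\]

\begin{defn}
The point $x$ is \emph{exceptional} if $\delta(x)\geq2$. The local system \emph{degenerates} if $\fg$ is spanned by the Lie algebras of all the inertia subgroups of $\Pibar$ at the cusps.
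\end{defn}

\begin{thm}\label{thm:general}
Let $\rho$ be a local system on $S$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\rho$ degenerates, and $\mathcal E$ is the set of all exceptional points.
\item[(b)] $\mathcal E$ is the set of exceptional points at which a given non-constant $z\in K(S)$ takes a value that is integral outside a given finite set of primes.
\end{enumerate}
Then there are constants $c$ and $N$ such that, for every real $d\geq2$:
\begin{enumerate}
\item[(1)] $\mathcal E$ has at most $d^c$ points of degree at most $d$;
\item[(2)] there are no $x_1,\dots,x_N\in\mathcal E$ of degree at most $d$ with $h(x_1)\geq d^c$ and $h(x_{i+1})\geq d^c\,h(x_i)$ for all $i<N$.
\end{enumerate}
\end{thm}

\begin{rem}\label{rem:one}
We do not assume that $\fg$ is semisimple, and in this generality the points with $\delta(x)=1$ must be left out. For example, the Kummer local system on $\mathbb G_m$ attached to the pair $(x,2)$ has $\delta(2^k)=1$ for all $k$. In the semisimple case little is lost. It is classical that $\mathfrak{sl}_2$ is the only simple Lie algebra in characteristic zero with a subalgebra of codimension one. So if $\fg$ is simple and different from $\mathfrak{sl}_2$, then $x$ is exceptional exactly when $\Pi_x$ is not open in $\Pi$. Absolutely special points are always exceptional, by Lemma \ref{lem:hodge}.
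\end{rem}

\subsection{Related work}

The closest result is that of Cadoret and Tamagawa \cite{CT}. For perfect $\fg$ they prove that only finitely many points of degree at most $d$ have $\delta(x)>0$, and they need no degeneration. Their proof combines growth of gonality with Faltings's theorem on subvarieties of abelian varieties. Counting versions of the latter, such as \cite{Rem}, are exponential in a Mordell--Weil rank, which here belongs to a Jacobian whose dimension grows with $d$. Our proof uses neither gonality nor Faltings's theorem.

Polynomial height bounds for special points go back to Andr\'e \cite[Ch.~X]{And}. They have been developed by Daw and Orr \cite{DO} and by Urbanik \cite{Urb}, among others. Recent work proves the Zilber--Pink conjecture for curves in $\mathcal A_2$ \cite{OA2} and in $Y(1)^3$ \cite{Pap} with no hypothesis at the boundary. For abelian varieties, \cite[Thm.~1.5]{BBDU} bounds the discriminant of the lattice of Hodge tensors polynomially in the degree \emph{and the height}. Our count has no dependence on the height and is not limited to abelian motives.

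OpenAI has announced comparison theorems between periods, $\ell$-adic monodromy groups and Mumford--Tate groups \cite{OPer,OMT}. We know them only through the account in \cite{Ising}, and we do not use them. Whenever the Hodge tensors of the fibres are known to be Tate for one fixed prime, the proofs of Theorems \ref{thm:hodge} and \ref{thm:heights} apply to all algebraic points of the Hodge locus.

Several ingredients of the proof are borrowed. Passing to \'etale covers to improve an approximation is Siegel's idea \cite{Sie}; see \cite{MR} for a modern form. The use of several points follows \cite{BBU} and, earlier, \cite{DZ}. Step (1) combines Runge's method, in the form of \cite{Bom,BP}, with an $\ell$-adic version of the analysis at finite places that is familiar from the $G$-function method. Covers of large degree are used to count points in \cite{ELV}. Counting approximations of bounded degree through a few admissible ranges of heights is standard in quantitative forms of the theorems of Roth and Wirsing \cite{Eve}.

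\section{Algebraic functions and height bounds}\label{sec:tools}

For algebraic numbers, $h$ denotes the absolute logarithmic Weil height. For a vector, a linear form or a polynomial it denotes the projective height of the coefficients. The absolute value $|\cdot|_v$ at a place $v$ of a number field $L$ extends a standard one on $\Q$, and $v$ has weight $\epsilon_v=[L_v:\Q_v]/[L:\Q]$ in the product formula.

\subsection{Siegel's lemma and two zero estimates}

\begin{lem}[{Bombieri--Vaaler, see \cite[\S2.9]{BG}}]\label{lem:siegel}
Let $V\subset L^n$ be a subspace of codimension $k<n$. Suppose that $V\otimes_L\Qbar$ is cut out by linear forms of height at most $H$. Then $V$ contains a non-zero vector of height at most
\[
\frac{k}{n-k}\Bigl(H+\frac12\log n\Bigr)+\frac{\log|\operatorname{disc}L|}{2[L:\Q]} .
\]
\end{lem}

The \emph{index} of a non-zero power series $\sum_jF_j\prod_i(z_i-a_i)^{j_i}$ at $a$, with respect to weights $E_1,\dots,E_N$, is the least value of $\sum_ij_i/E_i$ with $F_j\neq0$.

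\begin{lem}[{Roth, see \cite[Lemma 6.3.7]{BG}}]\label{lem:roth}
Let $F\in\Qbar[z_1,\dots,z_N]$ be non-zero, of degree at most $E_i$ in $z_i$. Let $a\in\Qbar{}^N$ and $0<\tau\leq1/2$. Suppose that $E_{i+1}\leq\tau E_i$ for $i<N$, and that
\[
\min_iE_i\,h(a_i)\geq\tau^{-1}\bigl(h(F)+4NE_1\bigr).
\]
Then the index of $F$ at $a$ with respect to $(E_i)$ is at most $2N\tau^{1/2^{N-1}}$.
\end{lem}

\begin{lem}[{Schwartz--Zippel with multiplicities \cite{DKSS}}]\label{lem:grid}
Let $Z\subset\Qbar$ be finite. If a non-zero polynomial $F$ in $N$ variables vanishes to order at least $k>0$ at every point of $Z^N$, then $|Z|\leq(\deg F)/k$.
\end{lem}

\subsection{Radii of convergence, after Dwork and Robba}

\begin{thm}[{\cite[Thm.~3.1]{DR}, see also \cite{BB}}]\label{thm:DR}
Let $\Phi\in\C_p[z,\theta]$ be monic of degree $r$ in $\theta$. Suppose that $\Phi$ has $r$ distinct roots in $\C_p[[z-a]]$ for every $a$ with $|a|<1$. Then its roots in $\C_p[[z]]$ converge for $|z|<1$ if $r<p$, and for $|z|<(rp^{1/(p-1)})^{-1}$ in general.
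\end{thm}

Fix a non-empty finite set $B\subset K$.

\begin{defn}
Let $Q\geq2$. A \emph{cover of complexity at most $Q$} is a geometrically connected finite \'etale cover $z:Y\to\mathbb A^1\setminus B$, defined over a number field containing $K$, for which two numbers are at most $Q$: its degree $r$, and the least common multiple $e$ of the orders $e_t$ of the poles $t$ of $z$ on the compactification of $Y$.
\end{defn}

For a place $v$ of $\Qbar$, put $c_v=2Q$ if $v$ lies over a prime $p\leq Q$, and $c_v=1$ otherwise. Put also
\[
b_v=\max\bigl(1,\max_{b\in B}|b|_v\bigr),\qquad R_v=c_v^{\,Q}\,b_v .
\]
In particular $R_v=b_v$ is independent of $Q$ when $v$ is archimedean. Summing over the places of any number field containing $K$, we have
\begin{equation}\label{eq:sums}
\sum_v\epsilon_v\log c_v\ll Q^2,\qquad \sum_v\epsilon_v\log R_v\ll_B Q^3 .
\end{equation}

\begin{lem}\label{lem:split}
Let $Y$ be a cover of complexity at most $Q$, viewed as a $v$-adic analytic space.
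\begin{enumerate}
\item[(1)] For $a\notin B$, the cover splits over the disc $|z-a|_v<c_v^{-1}\min_{b\in B}|a-b|_v$.
\item[(2)] The region $|z|_v>R_v$ of $Y$ is a disjoint union of punctured discs, one around each pole $t$, with coordinate $z^{-1/e_t}$.
\end{enumerate}
\end{lem}

\begin{proof}
An \'etale cover of degree $r\leq Q$ of an open disc, obtained by restricting an algebraic cover, splits once the radius is divided by $c_v$. At archimedean places this holds because discs are simply connected. At finite places it follows from Theorem \ref{thm:DR}, applied to the equation of an integral generator, since $p^{1/(p-1)}\leq2$. This gives (1).

For (2), pull back along $z=u^{-e}$ and normalize. The result is \'etale over the whole disc $|u|_v^e<1/b_v$, including its centre. It therefore splits where $|z|_v>c_v^eb_v$, and in particular where $|z|_v>R_v$. Dividing by the action of the $e$-th roots of unity gives (2).
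\end{proof}

We say that $y\in Y(\Qbar)$ is \emph{$v$-close} to the pole $t$ if it lies in the punctured disc around $t$.

\section{Main result on covers}\label{sec:covers}

\subsection{Statement of the main theorem}

Let $Y_1,\dots,Y_N$ be covers of complexity at most $Q$, of degrees $r_1,\dots,r_N$, all defined over a number field $L_0\supset K$. Let $t=(t_1,\dots,t_N)$ be a tuple of poles, and put
\[
\sigma=[L_0(t):L_0]\prod_{i=1}^N\frac{e_{t_i}}{r_i} .
\]
Fix real numbers $h_1,\dots,h_N\geq1$, and a real number $\mu\geq1$ with
\begin{equation}\label{eq:mu}
\sigma\,\mu^{N+1}Q^3\leq1 .
\end{equation}

\begin{defn}
A point $y\in\prod_iY_i(\Qbar)$ is a \emph{$C_0$-approximation} if $h(z(y_i))\leq h_i$ for all $i$, and there is a place $w$ of $\Qbar$ such that each $y_i$ is $w$-close to $t_i$ and
\begin{equation}\label{eq:close}
\log\frac{|z(y_i)|_w}{2R_w}\ \geq\ \frac{C_0\,[L_0(y):\Q]}{\mu}\,h_i .
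\end{equation}
\end{defn}

\begin{thm}\label{thm:covers}
There are positive constants $C_0$ and $C_1$, depending only on $N$ and $B$, with the following properties.
\begin{enumerate}
\item[(1)] Suppose that $h_1\geq Q^{C_1}$ and $h_{i+1}\geq Q^{C_1}h_i$ for $i<N$. Then there is no $C_0$-approximation with $h(z(y_i))=h_i$ for all $i$.
\item[(2)] Suppose that $Y_1=\dots=Y_N$ and $h_1=\dots=h_N$. If $Z\subset Y_1(\Qbar)$ and every point of $Z^N$ is a $C_0$-approximation, then $|Z|\leq Q^{C_1}$.
\end{enumerate}
\end{thm}

In the proof, constants implied by $\ll$ depend only on $N$ and $B$. We use a real parameter $D\to\infty$ and put $D_i=\lfloor D/h_i\rfloor$. Terms $o(D)$ may depend on all the other data, including the equations of the covers and the points under consideration.

\subsection{The auxiliary function}

Write $z_i$ for the function $z$ on $Y_i$. Choose a generator $\theta_i$ of $L_0(Y_i)$ over $L_0(z_i)$ that is integral over $\mathcal O_{L_0}[z_i]$. There are an integer $\kappa\geq0$ and numbers $A_v\geq1$ such that
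\begin{equation}\label{eq:theta}
|\theta_i^k|_v\leq A_v\max(1,|z_i|_v)^\kappa\qquad(0\leq k<r_i)
\end{equation}
everywhere on $Y_i$. Here $A_v=1$ at finite places, and $A_v$ is a single constant at archimedean places. By Lemma \ref{lem:split}(2) and Cauchy's inequality, the coefficient of $z_i^{-\beta}$ in the Puiseux expansion of $\theta_i^k$ at $t_i$ has absolute value at most $A_vR_v^{\kappa+\beta}$.

Consider functions on $\prod_iY_i$ of the form
\[
P=\sum_{0\leq m_i\leq D_i}\ \sum_{0\leq k_i<r_i}p_{m,k}\prod_iz_i^{m_i}\theta_i^{k_i}.
\]
There are $n=\prod_ir_i(D_i+1)$ monomials, and they are linearly independent. Put $|P|_v=\max|p_{m,k}|_v$, and let $h(P)$ be the height of the vector $(p_{m,k})$. Expand $P$ at $t$:
\[
P=\sum_\alpha P_\alpha\prod_iz_i^{D_i-\alpha_i},\qquad \alpha_i\in\tfrac1{e_{t_i}}\Z,\quad\alpha_i\geq-\kappa .
\]
Each $P_\alpha$ is a linear form in the $p_{m,k}$. Its coefficients are products of Puiseux coefficients with $\beta=\alpha_i-D_i+m_i\leq\alpha_i$. They are therefore bounded at $v$ by
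\begin{equation}\label{eq:rows}
A_v^N\prod_iR_v^{\kappa+\alpha_i}.
\end{equation}

\begin{lem}\label{lem:aux}
For large $D$ there is a non-zero $P$ with coefficients in $L_0$ such that $h(P)\ll\sum_iD_i$, and such that $P_\alpha=0$ whenever $\alpha_i<\mu D_i$ for all $i$.
\end{lem}

\begin{proof}
The vanishing conditions do not depend on the choice of the roots $z_i^{1/e_{t_i}}$, so they cut out a subspace defined over $L_0(t)$. Let $V$ be the intersection of its conjugates over $L_0$. Then $V$ is defined over $L_0$, and its codimension is at most
\[
[L_0(t):L_0]\prod_ie_{t_i}(\mu D_i+\kappa+1)=(\sigma\mu^N+o(1))\,n .
\]
By \eqref{eq:mu} we have $\sigma\mu^N\leq1/8$. The equations of $V$ are conjugates of forms $P_\alpha$ with $\alpha_i<\mu D_i$. By \eqref{eq:rows} and \eqref{eq:sums}, their heights are $\ll Q^3\mu\sum_iD_i$ for large $D$. Lemma \ref{lem:siegel} now gives a non-zero $P\in V$ with
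\[
h(P)\ll\sigma\mu^{N+1}Q^3\sum_iD_i+o(D).
\]
We conclude by \eqref{eq:mu}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:covers}}

\subsubsection{Vanishing at approximations}

\begin{lem}\label{lem:vanish}
Let $C_0$ be large enough in terms of $N$ and $B$, and let $y$ be a $C_0$-approximation. For large $D$, the index of $P$ at $y$, in the coordinates $z_i$ and with respect to $(D_i)$, is at least $Q^{-2}$.
\end{lem}

\begin{proof}
Put $L=L_0(y)$ and $a_i=z(y_i)$. Let $\xi\in L$ be the coefficient of $\prod_i(z_i-a_i)^{j_i}$ in the Taylor series of $P$ at $y$, where $\sum_ij_i/D_i\leq Q^{-2}$. We show that $\xi=0$.

For each place $v$ put
\[
\varrho_{i,v}=c_v^{-1}\min\bigl(1,\min_{b\in B}|a_i-b|_v\bigr).
\]
Since $h(a_i-b)\ll h_i$ for $b\in B$, the estimate \eqref{eq:sums} gives
\begin{equation}\label{eq:radii}
\sum_v\epsilon_v\log\varrho_{i,v}^{-1}\ll Q^2h_i .
\end{equation}
By Lemma \ref{lem:split}(1), the open polydisc with centre $a$ and radii $\varrho_{i,v}$ lifts to a polydisc $\Delta_v$ around $y$. Cauchy's inequality gives $|\xi|_v\leq\sup_{\Delta_v}|P|\cdot\prod_i\varrho_{i,v}^{-j_i}$.

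Let $\eta_v$ be $2$ at archimedean places and $1$ at finite places. By \eqref{eq:theta},
\begin{equation}\label{eq:trivial}
\log\sup_{\Delta_v}|P|\leq\log|P|_v+\sum_iD_i\log\bigl(\eta_v\max(1,|a_i|_v)\bigr)+o(D),
\end{equation}
where the error term vanishes outside a finite set of places independent of $D$.

At the place $w$ we can do better. Put $\lambda=C_0[L:\Q]/\mu$. By \eqref{eq:close} we have $|a_i|_w>2R_w\geq2$. Hence on $\Delta_w$
\[
|z_i|_w\geq|a_i|_w/2\geq R_we^{\lambda h_i}.
\]
As $\Delta_w$ is connected, it lies in the product of the punctured discs around the $t_i$, where the Puiseux expansion converges. By \eqref{eq:rows}, on $\Delta_w$ we have
\[
|P|\leq e^{o(D)}\,|P|_w\prod_i|z_i|_w^{D_i}\sum_{\alpha:\,P_\alpha\neq0}\ \prod_i\Bigl(\frac{R_w}{|z_i|_w}\Bigr)^{\alpha_i}.
\]
Every $\alpha$ in this sum has $\alpha_i\geq\mu D_i$ for some $i$. Summing geometric series, we see that the sum is at most $e^{-\lambda\mu D+o(D)}$. So at $w$ we may subtract $C_0[L:\Q]D$ from the right side of \eqref{eq:trivial}.

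Suppose that $\xi\neq0$. The place of $L$ below $w$ has weight at least $1/[L:\Q]$. The product formula and \eqref{eq:radii} therefore give
\[
C_0D\ll h(P)+\sum_iD_ih_i+Q^2\sum_ij_ih_i+o(D).
\]
Now $D_i\leq D_ih_i\leq D$ and $\sum_ij_ih_i\leq DQ^{-2}$. With Lemma \ref{lem:aux}, the right side is $\ll D$ for large $D$. This is impossible if $C_0$ is large enough.
\end{proof}

\subsubsection{Descent to a polynomial}

The variety $\prod_iY_i$ is irreducible, and has degree $r=\prod_ir_i\leq Q^N$ over $(\mathbb A^1\setminus B)^N$. Let $F$ be the norm of $P$ to $L_0(z_1,\dots,z_N)$. It is non-zero. It is a polynomial because the $\theta_i$ are integral. By \eqref{eq:theta} its degree in $z_i$ is at most $r(D_i+\kappa)$, hence at most $E_i:=2rD_i$ for large $D$. Estimating $F$ on the unit torus at each place, again by \eqref{eq:theta}, we find
\begin{equation}\label{eq:hF}
h(F)\leq r\,h(P)+o(D)\ll r\sum_iD_i .
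\end{equation}

Let $y$ be a $C_0$-approximation and $a=z(y)$. Near $a$, the polynomial $F$ is a product of $r$ power series, one of which is the expansion of $P$ at $y$. By Lemma \ref{lem:vanish}, the index of $F$ at $a$ with respect to $(E_i)$ is at least
\begin{equation}\label{eq:index}
(2rQ^2)^{-1}\geq Q^{-N-3}.
\end{equation}

\subsubsection{Separated heights: proof of (1)}

Put $\tau=(4NQ^{N+3})^{-2^{N-1}}$, and suppose that $y$ is as in (1). For large $D$ we have $E_ih(a_i)\geq rD$, while \eqref{eq:hF} gives $h(F)+4NE_1\ll rD/h_1$. Moreover $E_{i+1}/E_i$ tends to $h_i/h_{i+1}$. So the hypotheses of Lemma \ref{lem:roth} hold if $C_1$ is large enough. The index of $F$ at $a$ is then at most $Q^{-N-3}/2$, which contradicts \eqref{eq:index}.

\subsubsection{Comparable heights: proof of (2)}

We may assume that $Z$ is finite, and choose one $D$ that is large enough for all points of $Z^N$. The polynomial $F$ has total degree at most $NE_1$. By \eqref{eq:index} it vanishes to order at least $Q^{-N-3}E_1$ on $z(Z)^N$. Lemma \ref{lem:grid} gives $|z(Z)|\leq NQ^{N+3}$, and so $|Z|\leq NQ^{N+4}$. \qed

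\section{Monodromy-theoretic preliminaries}\label{sec:monodromy}

In proving Theorem \ref{thm:general} we may replace $K$ by a finite extension and $S$ by a finite \'etale cover. This changes neither $\delta$ nor the property of degenerating, and it changes degrees and heights by bounded factors. We therefore assume, except in \S\ref{sec:hodgelemma}, that:
\begin{itemize}
\item $\Pi\subset1+\ell^2M_m(\Z_\ell)$, so that $\Pi$ is a pro-$\ell$ group;
\item the Zariski closure of $\Pibar$ is connected;
\item the cusps are $K$-rational.
\end{itemize}
The letter $C$ denotes a constant that depends only on the fixed data and may change from line to line.

\subsection{Level covers}

Let $G_n$ be the image of $\Pi$ in $\GL_m(\Z/\ell^n)$. Let $S_n\to S$ be the corresponding Galois cover, which is connected over $K$, and let $S_\infty=\varprojlim S_n$. Given $x\in S(\Qbar)$, choose $\tilde x\in S_\infty(\Qbar)$ above it. This choice singles out $\Pi_x$ in its conjugacy class. Let $H\subset G_n$ be the image of $\Pi_x$, and let $y$ be the image of $\tilde x$ in $S_n/H$. Then $K(y)=K(x)$. We write $Y_n(x)$ for the geometric component of $S_n/H$ that contains $y$. It is defined over a subfield of $K(x)$.

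\begin{lem}\label{lem:level}
The group $G_n$ has at most $\ell^{Cn}$ elements and at most $\ell^{Cn}$ subgroups. The ramification indices of $Y_n(x)$ over the cusps divide $\ell^n$. If $x$ is exceptional, then $Y_n(x)$ has degree at least $\ell^{2n}/(C\deg x)$ over $S_{\Qbar}$.
\end{lem}

\begin{proof}
The closed subgroups of $\GL_m(\Z_\ell)$ are topologically generated by a bounded number of elements \cite{DDMS}, which gives the first assertion. Every element of $G_n$ has order dividing $\ell^n$, which gives the second.

The logarithm is an isometry on $1+\ell^2M_m(\Z_\ell)$. It maps $\Pi_x$ into $\Lie\Pi_x\cap M_m(\Z_\ell)$, so $|H|\leq\ell^{n\dim\Pi_x}$. It maps $\Pi$ onto a neighbourhood of $0$ in $\Lie\Pi$, so $|G_n|\geq\ell^{n\dim\Pi}/C$. Hence $[G_n:H]\geq\ell^{2n}/C$ when $\delta(x)\geq2$. Finally, $S_n/H$ is connected over $K$ and has a point of degree $\deg x$. So it has at most $\deg x$ geometric components, all of the same degree over $S_{\Qbar}$.
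\end{proof}

\subsection{Exceptional points are nearly integral}

For each cusp $s$, fix a non-constant $z_s\in K(S)$ whose only pole is $s$.

\begin{prop}\label{prop:integral}
Suppose that $\rho$ degenerates. There are a finite set $T$ of places of $\Q$ and a constant $C$ with the following property. If $\delta(x)>0$, then for some cusp $s$ and some place $w$ of $K(x)$ above $T$,
\[
\log^+|z_s(x)|_w\geq h(x)/C-C .
\]
\end{prop}

\begin{proof}
\emph{Choice of a level.} Put $\fg_0=\fg\cap M_m(\Z_\ell)$. For each cusp $s$, fix an inertia group $I_s\subset\Pibar$ and an element $\nu_s\in\fg_0$ that spans $\Lie I_s$. Give $\Pibar$ its Haar probability measure.

Let $\phi:\fg_0\to\Z_\ell$ be a surjective linear form. Since $\rho$ degenerates, there is a cusp $s$ for which $g\mapsto\phi(g^{-1}\nu_sg)$ is not identically zero on $\Pibar$. Non-empty open subsets of $\Pibar$ are Zariski dense in it, so this analytic function vanishes identically on none of them. Its zero set therefore has measure zero. For large $n$ we get
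\begin{equation}\label{eq:quarter}
\operatorname{vol}\{g\in\Pibar:\ \phi(g^{-1}\nu_sg)\equiv0\bmod\ell^n\}\leq1/4 .
\end{equation}
This inequality depends only on $\phi$ modulo $\ell^n$, and it persists when $n$ increases. The surjective forms make up a compact set. So we can fix one $n$ such that every $\phi$ satisfies \eqref{eq:quarter} for some $s$.

\emph{A small set of cusps.} Let $\delta(x)>0$. Choose $\phi$ vanishing on $\fk_x\cap\fg_0$, and choose $s$ as in \eqref{eq:quarter}. Let $\tilde S$ be the geometric component of $S_\infty$ through $\tilde x$. It is a Galois cover of $S_{\Qbar}$ with group $\Pibar$. We have $Y:=Y_n(x)=\tilde S/U$, where $U$ consists of the elements of $\Pibar$ that are congruent modulo $\ell^n$ to an element of $\Pi_x$.

The points of the compactification of $\tilde S$ above $s$ correspond to the cosets $I_sg$, and the point $I_sg$ has stabilizer $g^{-1}I_sg$. The cusps of $Y$ above $s$ correspond to the double cosets $I_sgU$, and their ramification indices are proportional to the measures of these double cosets. Put
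\[
\mathcal A=\{g\in\Pibar:\ g^{-1}\nu_sg\in\fk_x+\ell^n\fg_0\}.
\]
The group $I_s$ centralizes $\nu_s$, and $\Pi_x$ normalizes both $\fk_x$ and $\fg_0$. Hence $\mathcal A$ is a union of double cosets. Let $E$ be the part of the polar divisor of $z_s$ on the compactification of $Y$ that is supported on the corresponding cusps. By \eqref{eq:quarter}, $E$ has at most a quarter of the degree of the whole polar divisor.

As $n$ is fixed, only finitely many triples $(s,Y,E)$ occur. The height machine therefore gives, uniformly in $x$,
\begin{equation}\label{eq:runge}
h_E(y)\leq\tfrac12h(z_s(x))+C .
\end{equation}

\emph{Good primes.} Choose $T$ to contain $\infty$ and $\ell$, and so large that the following hold outside $T$. The curve $\Sbar$ and the compactifications of the finitely many curves $S_n/H$ have smooth proper models on which the cusps are disjoint. The covering maps and the functions $z_s$ extend to finite morphisms. The local system extends to the complement of the cusps.

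Let $w$ be a place of $\Qbar$ outside $T$ with $|z_s(x)|_w>1$. Then $x$ and $s$ have the same reduction. Let $\mathcal R$ be the strict henselization of the model of $\Sbar$ at that point, and let $\varpi\in\mathcal R$ be an equation for $s$. Consider the pullback of $S_\infty$ to $\operatorname{Spec}\mathcal R[1/\varpi]$, and its component through $\tilde x$. By Abhyankar's lemma this component is obtained by adjoining $\ell$-power roots of $\varpi$. It thus determines a single point $I_sg$ above $s$, and its Galois group is $g^{-1}I_sg$.

Since $\varpi(x)$ has positive valuation, the inertia group of $K(x)$ at $w$ acts on $\tilde x$ through an open subgroup of $g^{-1}I_sg$. Hence $g^{-1}\nu_sg\in\fk_x$, and so $g\in\mathcal A$. The point $y$ has the same reduction as the cusp $I_sgU$, which lies in the support of $E$. It follows that $\log|z_s(x)|_w$ equals the local height of $y$ at $w$ with respect to $E$.

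\emph{Conclusion.} Work over a number field over which $x$ and $E$ are defined. Local heights with respect to an effective divisor are bounded below, and are non-negative outside $T$. So the places outside $T$ contribute at most $h_E(y)+C$ to $h(z_s(x))$. By \eqref{eq:runge}, the places above $T$ contribute at least $\frac12h(z_s(x))-C$. Their weights add up to $|T|$, and $h(z_s(x))\geq h(x)/C-C$. The proposition follows.
\end{proof}

\subsection{A Hodge-theoretic lemma}\label{sec:hodgelemma}

Let $\V$ be as in the introduction, let $\rho$ be its $\ell$-adic realization, and put $\fm=\Lie\mathbf M$. The algebra $\fm$ is semisimple, and it is a sub-Hodge structure of $\operatorname{End}\V_x$ at every point $x$ \cite{Del71,And92}. An open subgroup of $\Pibar$ is Zariski dense in the semisimple group $\mathbf M_{\Q_\ell}$, so $\fg=\fm\otimes\Q_\ell$. In particular $\rho$ degenerates if $\V$ does.

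\begin{lem}\label{lem:hodge}
Suppose that $\V_x$ has a Hodge tensor $\gamma$ that is not fixed by $\mathbf M$ and whose $\ell$-adic realization is a Tate tensor. Then $\delta(x)\geq2$. In particular, absolutely special points are exceptional.
\end{lem}

\begin{proof}
The algebra $\fk_x$ preserves the line spanned by $\gamma$. The polarization is $\mathbf M$-invariant and does not vanish on $(\gamma,\gamma)$, so $\fk_x$ kills $\gamma$. Thus $\fk_x\subset\fm_\gamma\otimes\Q_\ell$, where $\fm_\gamma\neq\fm$ is the annihilator of $\gamma$.

Now $\fm_\gamma$ is a sub-Hodge structure of $\fm$, and the trace form polarizes $\fm$ up to sign. Hence $\fm=\fm_\gamma\oplus\fm_\gamma^\perp$, and $\fm_\gamma^\perp$ is stable under $\fm_\gamma$. If $\fm_\gamma^\perp$ were a line, it would be an abelian ideal of $\fm$, which is impossible. So $\delta(x)\geq2$. The last assertion holds because absolute Hodge tensors are Tate tensors \cite[I, Prop.~2.9]{DMOS}.
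\end{proof}

\section{Counting exceptional points and applications}\label{sec:applications}

\subsection{Exceptional points near a pole}

Fix a non-constant $z\in\Qbar(S)$ and a place $w$ of $\Qbar$. Let $B$ consist of $0$, the finite critical values of $z$, and the finite values of $z$ at the cusps. Define $b_w$ from $B$ as in Section \ref{sec:tools}. The next statement does not require $\rho$ to degenerate.

\begin{prop}\label{prop:near}
There are constants $N$ and $c$ with the following property. For $\Lambda\geq2$, let $\mathcal X=\mathcal X(z,w,\Lambda)$ be the set of exceptional points $x$, other than poles of $z$, such that $\deg x\leq\Lambda$ and
\begin{equation}\label{eq:X}
\log|z(x)|_w\geq\frac{h(x)}{\Lambda}+
\begin{cases}\log(2b_w)&\text{if $w$ is archimedean,}\\ \Lambda^c&\text{if $w$ is finite.}\end{cases}
\end{equation}
Then:
\begin{enumerate}
\item[(1)] there are no $x_1,\dots,x_N\in\mathcal X$ with $h(x_1)\geq\Lambda^c$ and $h(x_{i+1})\geq\Lambda^ch(x_i)$ for all $i<N$;
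\item[(2)] $|\mathcal X|\leq\Lambda^c$.
\end{enumerate}
\end{prop}

\begin{proof}
Enlarge $K$ so that $z$, its poles and the elements of $B$ are defined over $K$.

\emph{Choice of parameters.} By Lemma \ref{lem:level} there is an integer $k$, independent of $n$ and $x$, such that $Q=\ell^{kn}$ has two properties. First, composing $Y_n(x)\to S$ with $z$ and restricting to $\mathbb A^1\setminus B$ gives a cover of complexity at most $Q$. Second, $|G_n|^{\deg z}\leq Q$.

A fibre of a Galois cover with group $G_n$ over a rational point splits over an extension of degree at most $|G_n|$. So all the poles of $z$, on the compactifications of all the curves $S_n/H$, are defined over \emph{one} extension of $K$ of degree at most $Q$.

Put $N=16k+1$ and $\mu=\ell^{n/4}$. Let $C_0$ and $C_1$ be given by Theorem \ref{thm:covers}. Take the least $n$ such that
\begin{equation}\label{eq:n}
\mu\geq C_2\Lambda^{N+1},
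\end{equation}
where $C_2$ is a large constant. Then $Q\leq\Lambda^C$. If $c$ is large enough, \eqref{eq:X} implies
\begin{equation}\label{eq:X2}
\log\frac{|z(x)|_w}{2R_w}\geq\frac{h(x)}\Lambda .
\end{equation}
In particular, for $x\in\mathcal X$ we have $z(x)\notin B$, and the lift $y\in Y_n(x)$ is $w$-close to a pole $t$. By Lemma \ref{lem:level} and \eqref{eq:n}, the order $e_t$ of this pole and the degree $r$ of $z$ on $Y_n(x)$ satisfy
\[
e_t/r\leq C\Lambda\ell^{-n}\leq\ell^{-n/2}.
\]

\emph{Every tuple is an approximation.} Take any $x_1,\dots,x_N\in\mathcal X$, with covers $Y_i$, lifts $y_i$ and poles $t_i$. Let $L_0$ be generated over $K$ by the fields of definition of the components $Y_i$. Then $\sigma\leq Q\,\ell^{-nN/2}$, and so
\[
\sigma\mu^{N+1}Q^3\leq\ell^{\,n(4k-N/2+(N+1)/4)}=1 .
\]
This is \eqref{eq:mu}. Also $L_0(y)=K(x_1,\dots,x_N)$ has degree at most $[K:\Q]\Lambda^N$ over $\Q$.

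Fix $C_3\geq1$ such that $h(z(x))\leq C_3h(x)$ for all $x$. If $C_2$ is large enough, \eqref{eq:n} and \eqref{eq:X2} show that $(y_1,\dots,y_N)$ is a $C_0$-approximation for any numbers $h_i\geq1$ with
\[
h(z(x_i))\leq h_i\leq2C_3\,h(x_i).
\]

\emph{Proof of (1).} For points of large height, $h(z(x))$ and $h(x)$ have bounded ratio. So (1) follows from Theorem \ref{thm:covers}(1) with $h_i=h(z(x_i))$, for some exponent $c=c_1$.

\emph{Proof of (2).} First consider the points of $\mathcal X$ whose height lies in a dyadic interval $[X,2X)$, with $X\geq1$. Sort them according to the subgroup $H\subset G_n$ and the pole $t$. There are at most $\Lambda^C$ classes, by Lemma \ref{lem:level}. Within one class, the lifts lie on the same cover and are $w$-close to the same pole. Theorem \ref{thm:covers}(2), with all $h_i$ equal to $2C_3X$, bounds the size of the class by $Q^{C_1}$. So each dyadic interval accounts for at most $\Lambda^C$ points.

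By (1), the heights of the points of $\mathcal X$ are covered by at most $N$ intervals of the form $[X,2\Lambda^{c_1}X]$, the first of which starts at $1$. They are therefore covered by at most $C\log\Lambda$ dyadic intervals. This proves (2) after increasing $c$, which only makes $\mathcal X$ smaller.
\end{proof}

\subsection{Proof of Theorem \ref{thm:general}}

\subsubsection{Points of large height}

We claim that there is a finite list of pairs $(z,w)$, each consisting of a non-constant function and a place of $\Qbar$, with the following property. Every $x\in\mathcal E$ has a conjugate $x'$ over $K$ such that
\begin{equation}\label{eq:prox}
\log^+|z(x')|_w\geq h(x')/C-C
\end{equation}
for some pair in the list. In case (a), apply Proposition \ref{prop:integral} and fix one extension to $\Qbar$ of each place of $K$ above $T$. In case (b), the height of $z(x)$ comes entirely from a fixed finite set of places of $\Q$, and we argue in the same way.

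Conjugation preserves degrees, heights and $\delta$. Take $\Lambda=\max(d,2C)$, with $C$ as in \eqref{eq:prox}. There is then a constant $c_2\geq1$ such that, if $x\in\mathcal E$ has $\deg x\leq d$ and $h(x)\geq d^{c_2}$, the conjugate $x'$ lies in $\mathcal X(z,w,\Lambda)$.

Each $x'$ has at most $d$ conjugates. By Proposition \ref{prop:near}(2), there are thus at most $d^C$ such points $x$. Part (2) of the theorem also follows. Indeed, a sufficiently long chain has a long subchain belonging to a single pair $(z,w)$, and Proposition \ref{prop:near}(1) excludes this.

\subsubsection{Points of small height}

It remains to count the exceptional points with $\deg x\leq d$ and $h(x)\leq d^{c_2}$. Let $w$ be the place given by $\Qbar\subset\C$. Fix a non-constant $z_0\in K(S)$. Let $B_0\subset\PP^1(\Qbar)$ consist of $0$, $\infty$, the critical values of $z_0$, and its values at the cusps. For $a\in\Qbar$ put $z^{(a)}=1/(z_0-a)$, and put $z^{(\infty)}=z_0$. Write $b(a)$ for the number $b_w$ attached to $z^{(a)}$, and consider the open sets
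\[
W_a=\{x\in\Sbar(\C):\ |z^{(a)}(x)|>6\,b(a)\}.
\]
Those with $a\in B_0$ cover $z_0^{-1}(B_0)$. Away from $B_0$ the function $b(a)$ is locally bounded, so the remaining ones cover the rest of $\Sbar(\C)$. By compactness, finitely many of the $W_a$ suffice.

Take $\Lambda=d^{c_2}$. If one of our points $x$ lies in $W_a$, then
\[
\log|z^{(a)}(x)|\geq\log(2b(a))+1\geq\log(2b(a))+h(x)/\Lambda .
\]
So $x$ is a pole of $z^{(a)}$ or belongs to $\mathcal X(z^{(a)},w,\Lambda)$. By Proposition \ref{prop:near}(2) there are at most $d^C$ such points. This completes the proof. \qed

\subsection{Motivic applications}

\begin{proof}[Proof of Theorem \ref{thm:hodge}]
Combine Lemma \ref{lem:hodge} with Theorem \ref{thm:general}(1), in case (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:heights}]
Take $c$ and $N$ from Theorem \ref{thm:general}, and let $A\geq2c$. For large $X$, consider the absolutely special points with $h(x)>(\deg x)^A$ and $X\leq\log h(x)<2X$. They have degree at most $d=e^{2X/A}$ and height at least $d^c$. By Theorem \ref{thm:general}(2), their values of $\log h$ are covered by $N$ intervals of length $2cX/A$. They therefore give at most $N(2cX/A+2)$ integers. Summing over dyadic values of $X$, we find that the upper density is $O(cN/A)$. Now take $A$ large.
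\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pencil}]
Let $V$ be the $n$-th cohomology of a fibre. The geometric monodromy group is open in $\operatorname{Sp}(V)$ \cite[Thm.~5.10]{Del74}, and the local monodromies are non-trivial transvections. As $\fg=\mathfrak{sp}(V)$ is simple, the local system degenerates. Since $\dim V\geq4$, Remark \ref{rem:one} and Theorem \ref{thm:general} show that $\delta(x)=0$ for all but at most $d^c$ points of degree at most $d$. The similitude character is a non-trivial power of the cyclotomic character, so (1) holds at these points.

The cohomology of a power of $X_x$ is a sum of Tate twists of tensor powers of $V$, and the summands are cut out by algebraic correspondences. By (1), a Tate class in such a summand is invariant under $\operatorname{Sp}(V)$. By Weyl's theorem the invariants are generated by the symplectic form, which comes from the diagonal. They are therefore algebraic, as in \cite[Lemma 6.10]{BBU}. This proves (2). An absolute Hodge class is a Tate class, hence a rational invariant of $\operatorname{Sp}(V)$, and (3) follows in the same way.
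\end{proof}

\begin{thebibliography}{99}

\bibitem{And} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem{And92} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part, \emph{Compositio Math.} 82 (1992).

\bibitem{BBDU} G.~Baldi, G.~Binyamini, C.~Daw and D.~Urbanik, On the likelihood of likely intersections, arXiv:2612.07478.

\bibitem{BBU} G.~Baldi, G.~Binyamini and D.~Urbanik, Algebraic Hodge generic points are dense, arXiv:2606.08882.

\bibitem{BB} Yu.~Bilu and A.~Borichev, Remarks on Eisenstein's theorem, \emph{J. Aust. Math. Soc.} 94 (2013).

\bibitem{BP} Yu.~Bilu and P.~Parent, Runge's method and modular curves, \emph{Int. Math. Res. Not.} (2011).

\bibitem{Bom} E.~Bombieri, On Weil's ``th\'eor\`eme de d\'ecomposition'', \emph{Amer. J. Math.} 105 (1983).

\bibitem{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

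\bibitem{CT} A.~Cadoret and A.~Tamagawa, A uniform open image theorem for $\ell$-adic representations, I and II, \emph{Duke Math. J.} 161 (2012) and 162 (2013).

\bibitem{DO} C.~Daw and M.~Orr, Zilber--Pink in a product of modular curves assuming multiplicative degeneration, \emph{Duke Math. J.} (2025).

\bibitem{DZ} P.~D\`ebes and U.~Zannier, Hilbert's irreducibility theorem and $G$-functions, \emph{Math. Ann.} 309 (1997).

\bibitem{Del71} P.~Deligne, Th\'eorie de Hodge II, \emph{Publ. Math. IH\'ES} 40 (1971).

\bibitem{Del74} P.~Deligne, La conjecture de Weil I, \emph{Publ. Math. IH\'ES} 43 (1974).

\bibitem{DMOS} P.~Deligne, J.~S.~Milne, A.~Ogus and K.~Shih, \emph{Hodge cycles, motives, and Shimura varieties}, Lecture Notes in Math. 900, Springer, 1982.

\bibitem{DDMS} J.~Dixon, M.~du Sautoy, A.~Mann and D.~Segal, \emph{Analytic pro-$p$ groups}, 2nd ed., Cambridge University Press, 1999.

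\bibitem{DKSS} Z.~Dvir, S.~Kopparty, S.~Saraf and M.~Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013).

\bibitem{DR} B.~Dwork and P.~Robba, On natural radii of $p$-adic convergence, \emph{Trans. Amer. Math. Soc.} 256 (1979).

\bibitem{ELV} J.~Ellenberg, B.~Lawrence and A.~Venkatesh, Sparsity of integral points on moduli spaces of varieties, \emph{Int. Math. Res. Not.} (2023).

\bibitem{Eve} J.-H.~Evertse, The number of algebraic numbers of given degree approximating a given algebraic number, in \emph{Analytic number theory (Kyoto, 1996)}, Cambridge University Press, 1997.

\bibitem{MR} D.~McKinnon and M.~Roth, Seshadri constants, Diophantine approximation, and Roth's theorem for arbitrary varieties, \emph{Invent. Math.} 200 (2015).

\bibitem{Ising} \emph{Odd Ising periods and their algebraic relations}, arXiv:2612.33855.

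\bibitem{OA2} OpenAI, Elliptic squares and Zilber--Pink for curves in $\mathcal A_2$, preprint, September 2026.

\bibitem{OPer} OpenAI, Monodromy and algebraic relations among periods, preprint, December 2026.

\bibitem{OMT} OpenAI, The Mumford--Tate conjecture for abelian varieties, preprint, December 2026.

\bibitem{Pap} G.~Papas, The Zilber--Pink conjecture for curves in $Y(1)^3$, arXiv:2611.39180.

\bibitem{Rem} G.~R\'emond, D\'ecompte dans une conjecture de Lang, \emph{Invent. Math.} 142 (2000).

\bibitem{Sie} C.~L.~Siegel, \"Uber einige Anwendungen diophantischer Approximationen, \emph{Abh. Preuss. Akad. Wiss.} (1929).

\bibitem{Urb} D.~Urbanik, Geometric $G$-functions and atypicality, \emph{Duke Math. J.} (2025).

\end{thebibliography}

\end{document}
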